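\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Local uniqueness in the whole supercritical phase\\ for level sets of strongly correlated Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The excursion set of a stationary Gaussian field on $\Z^d$ above level $h$ percolates when $h$ is below a critical level $h_*$. For fields with long-range correlations, the fine theory of the infinite cluster requires local uniqueness of large clusters, a property which defines a second threshold $\overline h\le h_*$. The two thresholds are known to agree for the Gaussian free field.

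In this paper, we prove that $\overline h=h_*$ for symmetric moving averages with non-negative kernels and a white noise component, however slow the polynomial decay of their correlations. The class contains the membrane model in all dimensions $d\ge5$ and the fields with covariance $(-\Delta)^{-\beta}$, $0<\beta<d/2$. For every $h<h_*$ we also obtain percolation in thick slabs and stretched exponential bounds on the diameter of finite clusters.
\end{abstract}

\section{Introduction}

Level sets of Gaussian fields are a basic example of percolation with long-range dependence. Their infinite cluster is well understood under the assumption of \emph{local uniqueness}: with high probability, a large box contains a large cluster, and all its large clusters are connected nearby. For instance, this assumption leads to bounds on chemical distances and to a shape theorem \cite{DRS}. The difficulty is to verify it up to the critical point, a statement known as supercritical sharpness.

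For Bernoulli percolation, supercritical sharpness goes back to Grimmett and Marstrand \cite{GM}, and it was recently extended to all transitive graphs in \cite{DERST}. Severo \cite{Sev} treated positively correlated smooth Gaussian fields with fast decay of correlations. Among Gaussian fields with non-summable correlations, it was proved for the free field by Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS}. For a wide class of other strongly correlated fields, Muirhead \cite{Mui} proved sharpness on the \emph{subcritical} side, and Schweiger \cite{Sch} verified that this class contains the membrane model. On the supercritical side, Chiarini and Nitzschner \cite{CN} showed that the membrane model satisfies $-\infty<\overline h\le h_*<\infty$. To our knowledge, the equality $\overline h=h_*$ has remained open for this model, and for strongly correlated fields in general.

In this paper we prove the equality for a general class of lattice fields. We start from an idea which R\'ath and Sapozhnikov \cite{RS} used to show that random interlacements percolate in the presence of noise. Local uniqueness is not a monotone event, but it can be replaced by two monotone statements about volumes. One says that some cluster has almost the typical density. The other says that all non-tiny clusters together have little more than that density, so that there is no room for a second one. Each statement can then be handled by tools for monotone events.

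\subsection{The model}\label{sec:model}

Let $d\ge2$, and let $W_j(y)$, $j\ge0$, $y\in\Z^d$, be independent standard Gaussian variables, which we call \emph{noises}. Given square-summable coefficients $q_j(y)$, we set
\[
\varphi(x)=\sum_{j\ge0}\sum_{y\in\Z^d}q_j(x-y)W_j(y),\qquad x\in\Z^d .
\]
We write $|\cdot|$ for the $\ell^\infty$-norm, and assume the following.
\begin{itemize}
\item[(A1)] All $q_j$ are non-negative, and $q_0=\sigma\mathbf 1_{\{0\}}$ for some $\sigma>0$.
\item[(A2)] For some $\alpha>0$ and $C<\infty$, the sum of $q_j(y)^2$ over all $(j,y)$ with $\max(j,|y|)>L$ is at most $CL^{-\alpha}$, for all $L\ge1$.
\item[(A3)] The law of $\varphi$ is invariant under permutations and sign changes of the coordinates.
\end{itemize}
The exponent $\alpha$ can be arbitrarily small.

Our main examples are the centered fields with covariance $(I-P)^{-\beta}$, where $P$ is the transition matrix of simple random walk and $0<\beta<d/2$. The case $\beta=1$ is the free field, and $\beta=2$ is the membrane model. To check the assumptions, let $\overline P=(I+P)/2$ and expand
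\[
(I-P)^{-\beta}=2^{-\beta}\sum_{n\ge0}c_n\overline P^{\,n},\qquad c_0=1,\quad 0<c_n\le Cn^{\beta-1}\ \text{ for }n\ge 1 .
\]
The matrix $\overline P$ is the covariance of the sum of $d$ independent moving averages with kernels $(4d)^{-1/2}\mathbf 1_{\{0,e_i\}}$. Hence $\overline P^{\,n}$ is the covariance of a sum of at most $d$ independent moving averages with non-negative kernels supported in $\{|y|\le n\}$. List all these kernels in order of increasing $n$. Then (A1) holds with $\sigma^2=2^{-\beta}$, and (A3) is clear. Since $\overline P^{\,n}(0,0)\le Cn^{-d/2}$, (A2) holds with $\alpha=d/2-\beta$.

Let $\cE^h=\{x:\varphi(x)\ge h\}$, and define
\[
\theta(h)=\PP[0\lr\infty\text{ in }\cE^h],\qquad h_*=\sup\{h:\theta(h)>0\}.
\]
The level $h_*$ is finite, see \cite{MuiDec}.

\section{Main results}

We write $B(x,N)=\{y:|x-y|\le N\}$ and $B(N)=B(0,N)$. Throughout the paper, $d\ge2$ and $\varphi$ satisfies (A1)--(A3).

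\begin{theorem}\label{thm:unique}
For every $h<h_*$ there exist $c>0$ and $C<\infty$ such that, for all $N\ge1$,
\begin{equation}\label{eq:exist}
\PP[B(N)\lr\infty\text{ in }\cE^h]\ge1-Ce^{-N^c}
\end{equation}
and
\begin{equation}\label{eq:unique}
\PP\left[\begin{array}{c}\text{all connected subsets of $\cE^h\cap B(N)$ of diameter at least $N/10$}\\ \text{lie in the same cluster of $\cE^h\cap B(2N)$}\end{array}\right]\ge1-Ce^{-N^c}.
\end{equation}
\end{theorem}

The threshold $\overline h$ is the supremum of the levels below which \eqref{eq:exist} and \eqref{eq:unique} always hold. Thus Theorem~\ref{thm:unique} says that $\overline h=h_*$. Our second result concerns slabs.

\begin{theorem}\label{thm:slab}
Let $d\ge3$ and $h<h_*$. There exists $R<\infty$ such that, almost surely, $\cE^h$ has an infinite cluster in $\Z^2\times[-R,R]^{d-2}$.
\end{theorem}

Applying \eqref{eq:exist} to $B(N/2)$ and \eqref{eq:unique} to $B(N)$, we obtain the following.

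\begin{corollary}
For every $h<h_*$ there exist $c>0$ and $C<\infty$ such that, for all $N\ge1$,
\[
\PP[0\lr B(N)^c\text{ and }0\nlr\infty\text{ in }\cE^h]\le Ce^{-N^c}.
\]
\end{corollary}

For the membrane model, the results of \cite{CN} on chemical distances, proved there for $h<\overline h$, now apply to all $h<h_*$. Together with \cite{Mui,Sch}, Theorem~\ref{thm:unique} shows that the phase transition of this model is sharp on both sides.

\begin{remark}
For the free field, Theorem~\ref{thm:unique} is due to \cite{DGRS}, and we only give another proof. We do not treat kernels that change sign, nor fields on $\mathbb R^d$.
\end{remark}

The overall plan is that of \cite{DGRS}: we compare $\varphi$ with a field of finite range by interpolation, and we merge clusters by the sprinkling method of Benjamini and Tassion \cite{BT}. The steps are carried out differently, by means of two ingredients.

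The first is a binary search, which shows that disconnection is unlikely for a supercritical field of finite range. The volume events of \cite{RS} attach a cluster to almost every cell of a partition of $\Z^d$. We colour a cell according to the side of the separating surface on which its cluster lies. A flow argument shows that this colouring can be predicted at a small cost in probability. We can then locate the surface along many lines at once, and a surface in a known position is very unlikely.

The second is an influence inequality, Lemma~\ref{l:influence}. It bounds the probability that a whole box is pivotal by influences of single noises, with a loss that is only polynomial in the size of the box. It takes the place of the multi-scale bridges of \cite{DGRS}. A related use of positive association appears in Cerf's two-arm estimate \cite{Cerf}.

The paper is organized as follows. Section~\ref{sec:notation} collects notation and tools, and Section~\ref{sec:seed} defines the seed events. The binary search is the subject of Section~\ref{sec:finite}. In Section~\ref{sec:remove} we return to $\varphi$ and prove that the seed events are likely. Section~\ref{sec:bad} contains the renormalization, and the theorems are proved in Section~\ref{sec:proofs}.

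\section{Notation and known results}\label{sec:notation}

\subsection{Notation}

A \emph{configuration} is a set $\omega\subseteq\Z^d$, whose sites are called open. Paths and clusters refer to nearest neighbours, and the prefix $*$ refers to neighbours in the $\ell^\infty$-norm. We write $X\lr Y$ in $\omega$ if a path in $\omega$ joins $X$ to $Y$. We let $\omega_s$ be the set of open sites whose cluster has at least $s$ sites. Positive constants $c$ and $C$ may change from line to line and depend on the parameters that are fixed at the time. We put
\[
\eta=1/100,\qquad \kappa=\min(\alpha,1)/4 .
\]

\subsection{Truncated fields}

Let $[t]_L$ be the point of $[-L,L]$ closest to $t$. For an integer $L\ge1$, define
\[
\varphi_L(x)=\sigma W_0(x)+\Big[\sum_{1\le j\le L}\ \sum_{y\in B(x,L)}q_j(x-y)W_j(y)\Big]_L .
\]
This is an increasing function of finitely many noises, all located in $B(x,L)$. By (A2) and Gaussian tail bounds, for large $L$,
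\begin{equation}\label{eq:approx}
\PP\big[|\varphi(x)-\varphi_L(x)|>L^{-\kappa}/4\big]\le e^{-L^\kappa}.
\end{equation}
By the Cauchy--Schwarz inequality, the coefficients that appear in $\varphi_{2L}(0)$ sum to at most $CL^d$. Hence, for large $L$,
\begin{equation}\label{eq:shift}
\begin{array}{c}\text{adding $\mu\in[0,L^{-d-1}]$ to all noises raises $\varphi_L$ and $\varphi_{2L}$}\\ \text{at each site by an amount in $[0,L^{-\kappa}/4]$.}\end{array}
\end{equation}
The fields $\varphi$ and $\varphi_L$ are stationary and ergodic. Because of the term $\sigma W_0$, the level sets of $\varphi_L$ have finite energy, so they have at most one infinite cluster \cite{BK}.

We use the Harris, Efron--Stein and Gaussian concentration inequalities, for which see \cite{BLM}. The next bound is standard, compare \cite{Cerf}.

\begin{lemma}\label{l:twopoint}
Let $h<h_*$. For all large $L$ and all $x,y$ with $|x-y|\le9L$,
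\[
\PP\big[x\lr y\text{ in }\{\min(\varphi_L,\varphi_{2L})\ge h\}\cap B(x,18L)\big]\ge cL^{-2d^2}.
\]
\end{lemma}

\begin{proof}
Fix $h'\in(h,h_*)$. By \eqref{eq:approx}, it suffices to prove the bound for $\cE^{h'}$. Let $0\le k\le 9L/2$. Since $\theta(h')>0$, a union bound and (A3) give $z\in B(k)$ with $z_1=k$ and $\PP[0\lr z\text{ in }\cE^{h'}\cap B(k)]\ge cL^{1-d}$. Reflect this event in the hyperplane $\{x_1=k\}$. By the Harris inequality, $0$ is connected to $2ke_1$ in $B(k)\cup B(2ke_1,k)$ with probability at least $cL^{2-2d}$. Now go from $x$ to $y$ one coordinate at a time, requiring one more open site for each odd displacement, and apply the Harris inequality again.
\end{proof}

\subsection{Combinatorial tools}

A family $\mathcal A\subseteq\{0,1\}^S$ \emph{shatters} $S'\subseteq S$ if its restrictions to $S'$ give all of $\{0,1\}^{S'}$. The Sauer--Shelah lemma \cite{Sauer} states that if $\mathcal A$ shatters no set of size greater than $v$, then $|\mathcal A|\le\sum_{i\le v}\binom{|S|}{i}$.

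For a finite $*$-connected set $\Gamma\subset\Z^d$, let $\overline\Gamma$ be the complement of the infinite component of $\Z^d\setminus\Gamma$. Let $\partial\Gamma$ be the set of $*$-neighbours of $\Gamma$ outside $\overline\Gamma$. By \cite[Lemma~2.23]{Kesten}, see also \cite{Timar},
\begin{equation}\label{eq:kesten}
\partial\Gamma\text{ is connected.}
\end{equation}

The last tool comes from the fractional form of the path packing theorem of Lov\'asz and Cherkassky \cite{Lov,Che}. We include the short proof.

\begin{lemma}\label{l:cuts}
Consider a finite graph with edge capacities $c_e\ge0$, a set $T$ of vertices and a vertex $o\notin T$. For $t\in T$, let $\lambda_t$ be the minimal capacity of a cut separating $t$ from $o$. Let $X$ be a uniformly random subset of $T$. Then the minimal capacity of a cut separating $X$ from $(T\setminus X)\cup\{o\}$ has mean at least $\frac14\sum_t\lambda_t$.
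\end{lemma}

\begin{proof}
Give non-negative weights to the paths joining distinct points of $T\cup\{o\}$, so that each edge $e$ carries total weight at most $c_e$. By linear programming duality, the largest possible total weight equals the minimum of $\sum_ec_e\ell_e$ over lengths $\ell_e\ge0$ for which these points are at mutual distance at least $1$.

For such lengths, put $f_t=(1/2-\mathrm{dist}(t,\cdot))_+$. These functions have disjoint supports, and $\sum_t|f_t(x)-f_t(y)|\le\ell_e$ for each edge $e=\{x,y\}$. For $0\le u<1/2$, the set $\{f_t>u\}$ contains $t$ but not $o$. Integrating over $u$ gives $\sum_ec_e|f_t(x)-f_t(y)|\ge\lambda_t/2$.

So there is a weighting of total weight at least $\frac12\sum_t\lambda_t$. The set $X$ separates the two ends of each path with probability $1/2$, and the cut must meet every such path.
\end{proof}

\section{Seed events}\label{sec:seed}

The following events are a version of those in \cite[Section~4]{RS}. Their parameters are a density $\vartheta\in(0,1]$ and integers $s,r,R$ with $s\le\min(r,(1-\eta)\vartheta r^d)$ and $R\ge2r$. For $z\in\Z^d$, let $Q_z=rz+[0,r)^d$. We refer to both $z$ and $Q_z$ as a \emph{cell}.

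\begin{definition}
A configuration $\omega$ belongs to $E_z$ if some cluster of $\omega\cap B(rz,R)$ has at least $(1-\eta)\vartheta r^d$ sites in each $Q_{z'}$ with $|z'-z|\le1$. It belongs to $F_z$ if $|\omega_s\cap Q_z|\le(1+\eta)\vartheta r^d$.
\end{definition}

The event $E_z$ is increasing, $F_z$ is decreasing, and both depend only on $\omega\cap B(rz,R)$.

\begin{lemma}\label{l:glue}
If $\omega\in E_z\cap F_z$, then the cluster in the definition of $E_z$ is unique. This cluster $\cC_z$ contains all but at most $2\eta\vartheta r^d$ sites of $\omega_s\cap Q_z$. If also $\omega\in E_{z'}\cap F_{z'}$ and $|z-z'|=1$, then $\cC_z\cap\cC_{z'}\ne\emptyset$.
\end{lemma}

\begin{proof}
Each of the clusters in question has at least $(1-\eta)\vartheta r^d$ sites in $\omega_s\cap Q_z$, a set of size at most $(1+\eta)\vartheta r^d$. Hence each misses at most $2\eta\vartheta r^d$ of its sites, and any two of them intersect.
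\end{proof}

\section{Disconnection is unlikely for truncated fields}\label{sec:finite}

In this section we prove the following estimate.

\begin{lemma}\label{l:finite}
Let $L\ge1$ and $a\ge2$ be integers. Assume that $\{\varphi_L\ge h+\varepsilon\}$ percolates for some $\varepsilon>0$. Then, for all large $m$,
\[
\PP\big[B(m)\nlr B(m^a)^c\text{ in }\{\varphi_L\ge h\}\big]\le e^{-\sqrt m}.
\]
\end{lemma}

Let $\theta_L$ be the percolation probability of the level sets of $\varphi_L$. It is monotone, so it has a continuity point in $(h,h+\varepsilon)$. Raising $h$ only increases the probability in the lemma. We may therefore assume that there are levels $h<h'<h''$ with
\[
\vartheta:=\theta_L(h)>0,\qquad\theta_L(h'')>(1-\eta)\vartheta .
\]
Let $\omega\supseteq\omega'\supseteq\omega''$ be the level sets of $\varphi_L$ above these three levels. Fix $s$ with $\PP[0\in\omega_s]<(1+\eta)\vartheta$, and put $N=m^a$. In this section, a cell $z$ is \emph{good} if $\omega\in E_z\cap F_z$, and \emph{bad} otherwise. We only consider cells contained in $B(3N/2)$.

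\subsection{Costly colourings}

Let $D$ be a non-empty decreasing event depending on finitely many sites. Let $H_D$ be the least number of sites whose removal from $\omega'$ gives a configuration in $D$. The second bound below is the thinning inequality of \cite{ACCFR}.

\begin{lemma}\label{l:hamming}
There exist $C<\infty$ and $\rho\in(0,1)$, not depending on $D$, such that for all $w\ge0$,
\[
\EE[H_D]\le C\big(1-\log\PP[\omega\in D]\big),\qquad \PP[H_D\le w]\le\rho^{-w}\,\PP[\omega''\in D].
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the Euclidean distance from the vector of the relevant noises to the set on which $\omega\in D$. It is a $1$-Lipschitz function which vanishes on that set. By Gaussian concentration, $\EE[\Delta^2]\le C(1-\log\PP[\omega\in D])$.

Changing the noises by a vector $v$ changes $\varphi_L$ by a vector of $\ell^2$-norm at most $C\|v\|_2$. So at most $C\|v\|_2^2$ sites change by more than $h'-h$. After these sites are removed, $\omega'$ is contained in the new value of $\omega$. Thus $H_D\le C\Delta^2$, which gives the first bound.

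For the second bound, condition on $\omega'$ and on the bounded field $\varphi_L-\sigma W_0$. The sites of $\omega'$ are then absent from $\omega''$ independently, each with probability at least some $\rho>0$. If all the sites of an optimal removal are absent, then $\omega''\in D$.
\end{proof}

For a set $S$ of cells and $\tau\in\{0,1\}^S$, let $D_\tau$ be the set of configurations $\xi$ for which there exists $U\subseteq B(N)$ with the following properties:
\begin{itemize}
\item no edge with both endpoints in $\xi$ joins $U$ to $U^c$;
\item if $\tau_z=1$, then $|(\xi_s\cap Q_z)\setminus U|\le2\eta\vartheta r^d$;
\item if $\tau_z=0$, then $|\xi_s\cap Q_z\cap U|\le2\eta\vartheta r^d$.
\end{itemize}
This event is non-empty and decreasing, and it depends on finitely many sites.

\begin{lemma}\label{l:costly}
For every $K<\infty$ one can choose $r$ and $R$ so that the following holds for all large $N$. Each cell is bad with probability at most $e^{-K}$, and for every set $S$ of cells there is $\tau\in\{0,1\}^S$ with
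\[
\PP[\omega\in D_\tau]\le e^{-K|S|}.
\]
\end{lemma}

\begin{proof}
Let $w$ be a large integer, to be chosen in terms of $K$. Let $D^z$ be the event that fewer than $(1-\eta)\vartheta r^d$ sites of $Q_z$ are connected to $B(2N)^c$. By the ergodic theorem, $\PP[\omega''\in D^z]\to0$ as $r\to\infty$, uniformly in $z$ and $N$. Using Lemma~\ref{l:hamming}, we choose $r$ so large that
\[
\PP[H_{D^z}\le w]\le1/2\qquad\text{and}\qquad w(1+2ds)\le r^d .
\]
By the ergodic theorem and uniqueness of the infinite cluster, taking $r$ and then $R$ large also makes the probability of a bad cell at most $e^{-K}$.

We now build a graph for Lemma~\ref{l:cuts}. Merge $B(2N)^c$ into a single vertex $o$. Give capacity $1$ to each lattice edge with both endpoints in $\omega'$. For $z\in S$, add a vertex $t_z$, joined to every site of $\omega'_s\cap Q_z$ by an edge of capacity $w/r^d$.

Suppose that $H_{D^z}>w$, and consider a cut separating $t_z$ from $o$. If it has more than $w$ lattice edges, its capacity exceeds $w$. Otherwise, remove one endpoint of each of these edges from $\omega'$. At least $(1-\eta)\vartheta r^d$ sites of $Q_z$ remain connected to $o$. They lie in $\omega'_s$ when $N\ge2s$, so their edges to $t_z$ are in the cut. In both cases the capacity is at least $(1-\eta)\vartheta w$. Hence
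\[
\EE[\lambda_{t_z}]\ge\tfrac12(1-\eta)\vartheta w .
\]

Next, suppose that $\omega'\setminus Y\in D_\tau$, with witness $U$. Consider the cut defined by $U\cup\{t_z:\tau_z=1\}$. It contains at most $2d|Y|$ lattice edges. Moreover, $\omega'_s\setminus(\omega'\setminus Y)_s$ has at most $(1+2ds)|Y|$ sites, since each of them lies in $Y$ or in a cluster of size less than $s$ adjacent to $Y$. So the capacity of the cut is at most $(2d+1)|Y|+2\eta\vartheta w|S|$.

Averaging over $\tau$ and using Lemma~\ref{l:cuts}, we find $\tau$ such that
\[
(2d+1)\,\EE[H_{D_\tau}]\ge\Big(\frac{1-\eta}8-2\eta\Big)\vartheta w|S|\ge\frac{\vartheta w|S|}{10}.
\]
The constant in the first bound of Lemma~\ref{l:hamming} does not depend on $w$ or $r$. The claim follows for large $w$.
\end{proof}

\subsection{Predicting the colours}

Let $\mathcal D=\{B(m)\nlr B(N)^c\text{ in }\omega\}$. On $\mathcal D$, let $U\subseteq B(N)$ be the union of the clusters of $\omega$ that meet $B(m)$. We colour the cells by
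\[
\chi_z=1\ \text{ if $z$ is good and }\cC_z\subseteq U,\qquad\chi_z=0\ \text{ otherwise}.
\]
By Lemma~\ref{l:glue},
\begin{equation}\label{eq:colour}
\text{if all cells of $S$ are good and $\chi=\tau$ on $S$, then $\omega\in D_\tau$.}
\end{equation}

Fix an integer $M>(2R+2L)/r$. A \emph{line} is a set of cells $\Z\times\{v\}$ with $v\in M\Z^{d-1}$. Cells chosen on distinct lines are good independently of each other. A set of cells is \emph{sparse} if it is contained in the union of the lines and has at most three cells on each. All cells of a sparse set $T$ are bad with probability at most $e^{-K|T|/3}$.

\begin{lemma}\label{l:predict}
Let $\gamma\in(0,1)$, and let $K$ in Lemma~\ref{l:costly} be large enough in terms of $\gamma$. Let $k\ge10/\gamma$ be an integer, let $G\subseteq\mathcal D$ be an event with $\PP[G]\ge e^{-k}$, and let $Z$ be a non-empty sparse set. Then there is a deterministic $\tau\in\{0,1\}^Z$ such that
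\[
\PP\big[G\cap\{\chi_z\ne\tau_z\text{ for at most $\gamma|Z|$ cells }z\in Z\}\big]\ge e^{-(1+\gamma)k}.
\]
\end{lemma}

\begin{proof}
Let $\nu=\PP[\,\cdot\,|\,G]$, and fix $S\subseteq Z$ with $|S|\le k$. The \emph{pattern} on $S$ consists of the set $T$ of its bad cells and the restriction of $\chi$ to $S\setminus T$. There are at most $3^k$ patterns. Call a pattern \emph{likely} if its $\nu$-probability is at least $3^{-k}/2$. The likely patterns have total $\nu$-probability at least $1/2$, and each has $\PP$-probability at least $e^{-3k}$.

In a likely pattern we therefore have $|T|\le9k/K$. Fix $T$, and suppose that the colourings in the likely patterns with this $T$ shatter a set $S'$. By \eqref{eq:colour}, $\PP[\omega\in D_\tau]\ge e^{-3k}$ for all $\tau\in\{0,1\}^{S'}$. Lemma~\ref{l:costly} then gives $|S'|\le3k/K$. By the Sauer--Shelah lemma, the number of likely patterns is at most
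\[
\Big(\sum_{i\le9k/K}\binom ki\Big)^2\le e^{\gamma k/2},
\]
provided that $K$ is large in terms of $\gamma$. By the Cauchy--Schwarz inequality, two independent samples $\chi,\chi'$ from $\nu$ agree on $S$ with probability at least $\frac14e^{-\gamma k/2}$.

Now let $S$ be the set of values of $k$ independent uniform elements of $Z$. If $\chi$ and $\chi'$ differ on more than $\gamma|Z|$ cells of $Z$, they agree on $S$ with probability at most $e^{-\gamma k}$. Hence they differ on at most $\gamma|Z|$ cells with probability at least $\frac14e^{-\gamma k/2}-e^{-\gamma k}\ge e^{-\gamma k}$. A suitable value of $\chi'$ serves as $\tau$.
\end{proof}

\subsection{The binary search}

\begin{proof}[Proof of Lemma~\ref{l:finite}]
Let $\gamma\le1/18$ be small, depending only on $a$. Take $K\ge2/\gamma$ as in Lemma~\ref{l:predict}. For any $n$ given cells on distinct lines,
\begin{equation}\label{eq:manybad}
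\PP[\text{at least $\gamma n$ of them are bad}]\le2^ne^{-K\gamma n}\le e^{-n}.
\end{equation}
Assume that $m$ is large and $\PP[\mathcal D]>e^{-\sqrt m}$. Call an ordered pair of cells $(z,z')$ \emph{correct} if $\chi_z=1$ and $\chi_{z'}=0$. We construct inductively
\begin{itemize}
\item a deterministic family of $n_j$ pairs, each contained in its own line;
\item an event $G_j\subseteq\mathcal D$ with $\PP[G_j]\ge e^{-k_j}$, on which at most $6\gamma n_j$ of these pairs are not correct.
\end{itemize}

There are $n_0\ge cm$ lines $\Z\times\{v\}$ with $Q_{(0,v)}\subseteq B(m)$. On each of them take the pair formed by $(0,v)$ and $(\lfloor N/r\rfloor+1,v)$. The second cell is disjoint from $B(N)$. So, on $\mathcal D$, the pair is correct whenever its first cell is good. By \eqref{eq:manybad}, we can find $G_0$ with $k_0=\lceil\sqrt m\rceil+1$.

Given the $j$-th family, let $Z$ consist of the two cells and the midpoint, rounded down, of every pair. Lemma~\ref{l:predict} provides $\tau$ and an event $G_{j+1}\subseteq G_j$, with $k_{j+1}=\lceil(1+\gamma)k_j\rceil\le(1+2\gamma)k_j$. On $G_{j+1}$, the colourings $\chi$ and $\tau$ differ on at most $3\gamma n_j$ cells of $Z$.

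Keep only the pairs which $\tau$ colours $(1,0)$. Since $G_{j+1}$ is not empty, their number satisfies $n_{j+1}\ge(1-9\gamma)n_j$. Split each kept pair at its midpoint, and retain the half which $\tau$ colours $(1,0)$. On $G_{j+1}$, at most $3\gamma n_j\le6\gamma n_{j+1}$ of the new pairs are not correct. This completes the induction.

After $J\le a\log_2m+2$ rounds, every pair consists of neighbouring cells. If $\gamma$ is small in terms of $a$, then for large $m$,
\[
k_J\le(1+2\gamma)^Jk_0\le m^{2/3},\qquad n_J\ge(1-9\gamma)^Jn_0\ge m^{3/4}.
\]
By Lemma~\ref{l:glue}, the second cell of a correct pair of neighbours is bad. Thus \eqref{eq:manybad} gives $e^{-k_J}\le\PP[G_J]\le e^{-n_J}$, a contradiction.
\end{proof}

\section{Removing the truncation}\label{sec:remove}

\subsection{An influence inequality}

Consider finitely many independent Gaussian variables $W_i$ with mean $\mu$ and variance $1$, together with an independent random element $\zeta$. Write $\PP_\mu$ for their joint law. In this subsection, monotonicity refers to the $W_i$ with $\zeta$ fixed. For an increasing event $A$, put
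\[
I_i(A)=\EE_\mu[(W_i-\mu)\mathbf 1_A]\ge0,\qquad\text{so that}\qquad\partial_\mu\PP_\mu[A]=\sum_iI_i(A).
\]

\begin{lemma}\label{l:influence}
Let $A$ be increasing, and let $G$ depend only on $(W_i)_{i\in J}$.
\begin{itemize}
\item[(a)] If $A'$ and $G$ are increasing and $A'\cap G\subseteq A$, then $\PP_\mu[G]\,\PP_\mu[A'\setminus A]\le4\sum_{i\in J}I_i(A)$.
\item[(b)] If $A'$ and $G$ are decreasing and $A'\cap G\subseteq A^c$, then $\PP_\mu[G]\,\PP_\mu[A'\cap A]\le4\sum_{i\in J}I_i(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\PP'$ be the conditional law given $\zeta$ and $(W_i)_{i\notin J}$, and let $p=\PP'[A]$. In case (a), the Harris inequality gives $\PP_\mu[G]\,\PP'[A']\le p$. Since also $\PP'[A'\setminus A]\le1-p$, we obtain
\[
\PP_\mu[G]\,\PP'[A'\setminus A]\le\min(p,1-p)\le2p(1-p).
\]
In case (b), the same argument applied to $A^c$ bounds $\PP_\mu[G]\,\PP'[A'\cap A]$ by $2p(1-p)$.

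By the Efron--Stein inequality, $p(1-p)$ is at most the sum over $i\in J$ of the expected variances of $\mathbf 1_A$ in the single variable $W_i$. In this variable, $A$ is a half-line $\{W_i-\mu>t\}$, up to a null set. Its indicator has variance at most $\frac12e^{-t^2/2}$, while the mean of $(W_i-\mu)\mathbf 1_A$ is $(2\pi)^{-1/2}e^{-t^2/2}$. Hence $p(1-p)\le2\sum_{i\in J}\EE'[(W_i-\mu)\mathbf 1_A]$. It remains to take expectations.
\end{proof}

\subsection{Disconnection}

\begin{lemma}\label{l:disconnect}
Let $h_0<h_*$, let $a\ge2$ be an integer, and let $b>0$. Then, for infinitely many $m$,
\[
\PP[B(m)\nlr B(m^a)^c\text{ in }\cE^{h_0}]\le m^{-b}.
\]
\end{lemma}

\begin{proof}
Suppose, on the contrary, that
\begin{equation}\label{eq:hyp}
\PP[B(m)\nlr B(m^a)^c\text{ in }\cE^{h_0}]>m^{-b}\qquad\text{for all large }m.
\end{equation}
Fix $\varepsilon>0$ with $h_0+5\varepsilon<h_*$. For $0\le m\le N/2$ and a field $\psi$, write
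\[
p(\psi,h)=\PP\big[B(m)\lr B(N)^c\text{ in }\{\psi\ge h\}\big].
\]
We claim that the following holds for all large $L$, all $N\ge L^{a+1}$, all $m\le N/2$ and all $h\in[h_0+\varepsilon,h_0+5\varepsilon]$:
\begin{equation}\label{eq:step}
p(\psi,h)\le p(\psi',h-2L^{-\kappa})\qquad\text{whenever }\{\psi,\psi'\}=\{\varphi_L,\varphi_{2L}\}.
\end{equation}

\emph{Step 1: interpolation.} Let $\zeta_x$, $x\in\Z^d$, be independent Bernoulli variables with parameter $t\in[0,1]$. Set $g(x)=\psi(x)$ if $\zeta_x=0$, and $g(x)=\psi'(x)+L^{-\kappa}$ if $\zeta_x=1$. Let the noises have mean $\mu\in[0,L^{-d-1}]$. Let $A$ be the event that $B(m)\lr B(N)^c$ in $\{g\ge h\}$, and let $\Pi(t,\mu)$ be its probability. Only finitely many variables are involved.

For a site $x$, let $A_x^+$ and $A_x^-$ be the events that $A$ occurs after all sites of $B(x,4L)$ are declared open, respectively closed. Switching $\zeta_x$ from $0$ to $1$ can destroy $A$ only if $\psi'(x)+L^{-\kappa}<\psi(x)$ and $A_x^+\setminus A_x^-$ occurs. These two events depend on disjoint sets of variables. By \eqref{eq:approx} and \eqref{eq:shift}, the first has probability at most $2e^{-L^\kappa}$. Therefore
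\begin{equation}\label{eq:dt}
\partial_t\Pi\ge-2e^{-L^\kappa}\sum_{x\in B(N+1)}\big(\PP_\mu[A_x^+\setminus A]+\PP_\mu[A\setminus A_x^-]\big).
\end{equation}

\emph{Step 2: pivotal boxes.} For $y,z\in B(x,4L+1)$, let $A_{y,z}$ be the increasing event that, in $\{g\ge h\}$,
\[
\big(y\in B(m)\text{ or }y\lr B(m)\big)\quad\text{and}\quad\big(z\notin B(N)\text{ or }z\lr B(N)^c\big).
\]
These events cover $A_x^+\setminus A$. Let $G$ be the event of Lemma~\ref{l:twopoint} for the pair $y,z$ at level $h_0+5\varepsilon$. Then $A_{y,z}\cap G\subseteq A$ and $\PP_\mu[G]\ge cL^{-2d^2}$. So Lemma~\ref{l:influence}(a) applies to $A_{y,z}\setminus A$.

Next, let $G'$ be the decreasing event that
\[
B(x,4L)\nlr B(x,(4L)^a)^c\quad\text{in }\{\max(\varphi_L,\varphi_{2L})+L^{-\kappa}\ge h\}.
\]
By \eqref{eq:hyp}, \eqref{eq:approx} and \eqref{eq:shift}, we have $\PP_\mu[G']\ge cL^{-b}$. On $(A_x^-)^c$, a path realizing $A$ must meet $B(x,4L)$. Its diameter is at least $N/2>2(4L)^a$, so it cannot exist on $G'$. Thus Lemma~\ref{l:influence}(b) applies with $A'=(A_x^-)^c$.

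The events $G$ and $G'$ depend only on noises located in $B(x,L^{a+1})$. Summing over $y$, $z$ and $x$, we find that the sum in \eqref{eq:dt} is at most $L^C\partial_\mu\Pi$. For large $L$, it follows that
\[
\partial_t\Pi+L^{-d-1}\partial_\mu\Pi\ge0 .
\]
Hence $\Pi(0,0)\le\Pi(1,L^{-d-1})$. By \eqref{eq:shift}, this proves \eqref{eq:step}.

\emph{Step 3: conclusion.} Fix a large $L_1$. Apply \eqref{eq:step} for $L=L_1,2L_1,4L_1,\dots$, as long as $L^{a+1}\le N$. The last field obtained has range greater than $N^{1/(a+1)}$, and we compare it with $\varphi$ on $B(N+1)$ by \eqref{eq:approx}. If $L_1$ is large, the changes of level add up to less than $\varepsilon$. So, for $h\in[h_0+2\varepsilon,h_0+5\varepsilon]$ and large $N$,
\[
p(\varphi,h)\le p(\varphi_{L_1},h-\varepsilon)+e^{-N^c},\qquad p(\varphi_{L_1},h)\le p(\varphi,h-\varepsilon)+e^{-N^c}.
\]
The first inequality, with $m=0$ and $N\to\infty$, shows that $\{\varphi_{L_1}\ge h_0+4\varepsilon\}$ percolates. Now take $N=m^a$. Lemma~\ref{l:finite} gives $p(\varphi_{L_1},h_0+3\varepsilon)\ge1-e^{-\sqrt m}$ for large $m$. By the second inequality, $p(\varphi,h_0)\ge1-e^{-\sqrt m}-e^{-m^c}$. This contradicts \eqref{eq:hyp}.
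\end{proof}

\subsection{The increasing seed event is likely}

\begin{lemma}\label{l:seed}
Let $h<h'<h_*$ and $\theta(h')>(1-\eta)\vartheta$. With $R=6r$, we have
\[
\limsup_{r\to\infty}\PP[\cE^h\in E_0]=1 .
\]
\end{lemma}

\begin{proof}
Put $b=2d^2+3d+2$ and $a=b+3$. By Lemma~\ref{l:disconnect}, we can let $L\to\infty$ along a sequence for which
\[
\PP[B(L)\nlr B(L^a)^c\text{ in }\cE^{h'}]\le L^{-ad-1}.
\]
Let $r=\lfloor L^a/10\rfloor$, $h_1=(h+h')/2$ and $\omega=\{\varphi_L\ge h_1\}\cap B(6r)$. Call a site \emph{anchored} if it is connected in $\omega$ to $\{|x|=6r\}$. By a union bound, the ergodic theorem for $\cE^{h'}$ and \eqref{eq:approx}, the following holds with probability tending to $1$:
\begin{equation}\label{eq:anchored}
\begin{array}{c}\text{each $B(x,L)$ with $x\in B(4r)$ contains an anchored site, and}\\ \text{each $Q_z$ with $|z|\le1$ contains at least $(1-\eta)\vartheta r^d$ anchored sites.}\end{array}
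\end{equation}

Declare each pair $x,y\in B(4r)$ with $|x-y|\le2L+1$ to be a \emph{shortcut}, independently with probability $\lambda$. Consider the graph on $\omega$ formed by the lattice edges and the shortcuts with both endpoints in $\omega$. Let $A$ be the event that some component of this graph has at least $(1-\eta)\vartheta r^d$ sites in each $Q_z$ with $|z|\le1$. Let $\Pi(\lambda,\mu)$ be the probability of $A$ when the noises have mean $\mu\ge0$.

\emph{Step 1: shortcuts can be removed.} Let $A^e$ be the event that $A$ occurs after the pair $e$ is made a shortcut. Then
\[
\partial_\lambda\Pi=(1-\lambda)^{-1}\sum_e\PP_\mu[A^e\setminus A].
\]
If the endpoints of $e$ are connected in $\omega$, then $A^e$ implies $A$. So Lemma~\ref{l:influence}(a) applies, with $G$ the event of Lemma~\ref{l:twopoint} at level $h_1$. Each noise is involved for at most $CL^{2d}$ pairs. Hence $\partial_\lambda\Pi\le CL^{2d^2+2d}\partial_\mu\Pi$ for $\lambda\le1/2$.

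For large $L$, the function $\Pi$ is therefore non-decreasing along the segment from $(L^{-b},0)$ to $(0,L^{-d-1})$. By \eqref{eq:shift} and \eqref{eq:approx},
\[
\Pi(L^{-b},0)\le\Pi(0,L^{-d-1})\le\PP[\cE^h\in E_0]+o(1).
\]

\emph{Step 2: shortcuts merge the anchored sites.} We show that $\Pi(L^{-b},0)\to1$, by the method of \cite{BT}. Fix $\omega$ satisfying \eqref{eq:anchored}. Let $J=\lceil\log_2|B(6r)|\rceil$, and add shortcuts in $J$ independent rounds, each with parameter $L^{-b}/J$. Put $r_j=4r-j\lfloor r/J\rfloor$. Let $\cU_j$ be the set of components after $j$ rounds that contain an anchored site of $B(r_j)$. It suffices to show that, with probability tending to $1$,
\begin{equation}\label{eq:halve}
|\cU_{j+1}|\le\max(1,|\cU_j|/2)\qquad\text{for all }j<J .
\end{equation}
Indeed, then $|\cU_J|=1$, and $A$ occurs because $r_J\ge3r$.

Condition on the first $j$ rounds. Let $\cU'$ consist of the members of $\cU_j$ that contain an anchored site of $B(r_{j+1})$. If $|\cU'|=1$, then $|\cU_{j+1}|=1$. Otherwise, let $\cC\in\cU'$ and $r_{j+1}\le t\le r_j-L$. The sphere $\{|x|=t\}$ contains an anchored site in $\cC$, and also one in another member of $\cU'$.

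To each site $x$ of this sphere assign an anchored site $v(x)\in B(x,L)$, with $v(x)=x$ if $x$ is anchored. The sphere is connected, so it contains neighbours $x,x'$ with $v(x)\in\cC$ and $v(x')\notin\cC$. A shortcut between $v(x)$ and $v(x')$ would join $\cC$ to another member of $\cU_j$.

Taking values of $t$ spaced by $3L$, we find at least $cr/(JL)$ distinct pairs of this kind. None of them becomes a shortcut in the next round with probability at most $\exp(-crL^{-b-1}J^{-2})\le e^{-L}$. If every member of $\cU'$ is joined to another member of $\cU_j$, then each member of $\cU_{j+1}$ contains at least two members of $\cU_j$. A union bound over $\cC$ and $j$ gives \eqref{eq:halve}.
\end{proof}

\section{Clusters of bad cells are small}\label{sec:bad}

We now fix $h<h_*$. Choose a continuity point $h_1\in(h,h_*)$ of $\theta$, and put $\vartheta=\theta(h_1)$. Then choose $\delta>0$ and $s$ such that
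\[
h_1+2\delta<h_*,\qquad\theta(h_1+2\delta)>(1-\eta)\vartheta,\qquad\PP[0\in(\cE^{h_1-\delta})_s]<(1+\eta)\vartheta .
\]
Let $R=6r$ and $\varphi^\circ=\varphi-\sigma W_0$. From now on, a cell $z$ is \emph{good} if
\[
\cE^{h_1}\in E_z,\qquad\cE^{h_1}\in F_z,\qquad\varphi^\circ\ge-T\text{ on }Q_z,
\]
and \emph{bad} otherwise. As in \cite[Section~5]{RS}, we renormalize the three ways of being bad separately.

\begin{lemma}\label{l:bad}
There exist $r$, $T$, $c$ and $C$ such that, for all $n\ge1$,
\[
\PP[\text{$0$ lies in a $*$-connected set of bad cells of diameter at least $n$}]\le Ce^{-n^c}.
\]
\end{lemma}

\begin{proof}
The failure of each of the three conditions is a decreasing event for a field $\psi$, equal to $\varphi$, $-\varphi$ and $\varphi^\circ$ respectively. It depends only on $\psi$ in $B(rz,6r)$. In each case, \eqref{eq:approx} provides approximations $\psi_L$ of range $L$.

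Fix an integer $l\ge120$ with $l^\kappa\ge4$, and put $l_k=l^k$ and $\Lambda=(7l)^{2d}$. Consider one of the three conditions. Let $G_{z,0}$ be the event that it fails at some cell of $B(z,1)$. For $z\in l_{k+1}\Z^d$, let $G_{z,k+1}$ be the event that $G_{z_1,k}\cap G_{z_2,k}$ occurs for some
\[
z_1,z_2\in l_k\Z^d\cap B(z,3l_{k+1})\qquad\text{with }|z_1-z_2|\ge30l_k .
\]
Then $G_{z,k}$ is decreasing in $\psi$, and it depends only on $\psi$ in $B(rz,10rl_k)$.

Let $\delta_0=\delta$ and $\delta_{k+1}=\delta_k-2(rl_k)^{-\kappa}$. All $\delta_k$ are positive if $r$ is large. Let $p_k$ be the probability that $G_{0,k}$ occurs for the field $\psi-\delta_k$. For $L=rl_k$, the field $\psi_L$ is independent on the boxes $B(rz_1,10L)$ and $B(rz_2,10L)$. Replacing $\psi$ by $\psi_L$ and back, we obtain
\[
p_{k+1}\le\Lambda\big(p_k^2+CL^de^{-L^\kappa}\big),\qquad\text{where }L^\kappa\ge r^\kappa4^k .
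\]
By Lemma~\ref{l:seed} and the ergodic theorem, there are arbitrarily large $r$ for which $p_0\le1/(4\Lambda)$ for the first two conditions. Given $r$, the same holds for the third if $T$ is large. For large $r$, induction gives $p_k\le2^{-2^k}/(2\Lambda)$. In particular, for the field $\psi$ itself,
\begin{equation}\label{eq:cascade}
\PP[G_{0,k}]\le2^{-2^k}.
\end{equation}

We claim that if a $*$-path of bad cells joins $B(z,l_k)$ to $B(z,2l_k)^c$, where $z\in l_k\Z^d$, then $G_{z,k}$ occurs for one of the three conditions. This is clear for $k=0$.

At scale $k+1$, the path visits cells $y_0,\dots,y_3$ with $|y_i-z|=l_{k+1}+40il_k$. Choose $z_i\in l_k\Z^d$ with $|z_i-y_i|\le l_k$. The path joins $B(z_i,l_k)$ to $B(z_i,2l_k)^c$. By induction, each $G_{z_i,k}$ occurs for one of the three conditions. Two of the four indices share the same condition, and so $G_{z,k+1}$ occurs for it. This proves the claim.

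For large $n$, the lemma follows from the claim and \eqref{eq:cascade}, with $k$ the largest integer such that $4l_k<n$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:unique} and Theorem~\ref{thm:slab}}\label{sec:proofs}

We keep the parameters of Lemma~\ref{l:bad}. For a good cell $z$, the cluster $\cC_z$ of Lemma~\ref{l:glue} refers to $\cE^{h_1}\subseteq\cE^h$.

\begin{proof}[Proof of Theorem~\ref{thm:slab} and of \eqref{eq:exist}]
Consider the cells of the plane $\Z^2\times\{0\}^{d-2}$. Suppose that no infinite path of good cells in this plane starts in $[-n,n]^2$. By planar duality, a $*$-circuit of bad cells encloses this square, possibly touching its boundary. The circuit meets the positive first axis at some $j\ge n$, and its diameter is at least $j$. By Lemma~\ref{l:bad}, this has probability at most $\sum_{j\ge n}Ce^{-j^c}$.

Along an infinite path of good cells, consecutive clusters $\cC_z$ intersect, by Lemma~\ref{l:glue}. Their union is an infinite connected subset of $\cE^h\cap(\Z^2\times[-6r,6r]^{d-2})$ which meets the first cell. Taking $n=\lfloor N/r\rfloor-1$ gives \eqref{eq:exist}. Letting $n\to\infty$ gives Theorem~\ref{thm:slab}.
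\end{proof}

\begin{proof}[Proof of \eqref{eq:unique}]
Let $N$ be large and $n=\lfloor\sqrt N\rfloor$. Let $\mathcal B$ be the family of $*$-components of bad cells that contain a cell $z$ with $|z|\le2N$. By Lemma~\ref{l:bad}, all of them have diameter less than $n$, except on an event of probability at most $Ce^{-N^c}$. We work outside this event.

Call a cell \emph{free} if it lies in no $\overline\Gamma$ with $\Gamma\in\mathcal B$. Free cells that meet $B(N)$ are good. We need two geometric facts.

(a) \emph{Every path of cells of diameter at least $n$ contains a free cell.} Suppose that its first cell is not free. Among the $\Gamma\in\mathcal B$ for which $\overline\Gamma$ contains this cell, take one with $|\overline\Gamma|$ maximal. The path leaves $\overline\Gamma$, and its first cell $z$ outside $\overline\Gamma$ is adjacent to $\Gamma$. Assume that $z\in\overline{\Gamma'}$ for some $\Gamma'\in\mathcal B$. The cells within distance $1$ of $\Gamma$ form a connected set which contains $z$ and avoids $\Gamma'$. Hence $\overline\Gamma\cup\{z\}\subseteq\overline{\Gamma'}$, contradicting maximality. So $z$ is free.

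(b) \emph{The clusters $\cC_z$ of all free cells meeting $B(N)$ lie in one cluster $\mathcal K$ of $\cE^{h_1}\cap B(2N)$.} Join two such cells by a path of cells meeting $B(N)$. If the path hits some $\Gamma\in\mathcal B$, then the cells just before its first visit and just after its last visit to $\Gamma$ belong to $\partial\Gamma$. By \eqref{eq:kesten}, we can replace the part between them by a path in $\partial\Gamma$, which consists of good cells. Repeating this, we get a path of good cells within distance $n+1$ of the original one. Lemma~\ref{l:glue} then gives (b).

Let $\mathcal F$ be the $\sigma$-algebra generated by $\varphi^\circ$ and $\cE^{h_1}$. The good cells, the free cells and $\mathcal K$ are $\mathcal F$-measurable. Given $\mathcal F$, the events $\{x\in\cE^h\}$ are independent. For $x\notin\cE^{h_1}$ with $\varphi^\circ(x)=u$, the conditional probability of this event is
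\[
1-\frac{\Phi((h-u)/\sigma)}{\Phi((h_1-u)/\sigma)},
\]
where $\Phi$ is the standard normal distribution function. This expression is positive and continuous in $u$, and it tends to $1$ as $u\to\infty$. So it is bounded away from $0$ on $[-T,\infty)$. Hence each good cell is entirely contained in $\cE^h$ with conditional probability at least some $\rho>0$, independently of the other cells.

Fix $x\in B(N)$, and explore its cluster in $\cE^h\cap B(N)$ one cell at a time. First reveal $\cE^h$ in the cell of $x$. At each further step, reveal a new cell which contains a site of $B(N)$ adjacent to the part of the cluster found so far. Every cell that meets the cluster is eventually revealed. If a revealed cell is free and entirely contained in $\cE^h$, then $x$ is connected to $\mathcal K$ in $\cE^h\cap B(2N)$.

If the cluster has diameter at least $N/10$, then the cells that it meets contain at least $c\sqrt N$ disjoint paths of diameter at least $n$. By (a), at least $c\sqrt N$ free cells are then revealed. Therefore, the conditional probability that the cluster has diameter at least $N/10$ and is not connected to $\mathcal K$ in $\cE^h\cap B(2N)$ is at most $(1-\rho)^{c\sqrt N}$. A union bound over $x\in B(N)$ proves \eqref{eq:unique}, and with it Theorem~\ref{thm:unique}.
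\end{proof}

\end{document}
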